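\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\wt}{\operatorname{wt}}

\title{Polynomial Evaluation Codes at Capacity, in the Plane and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evaluating the bivariate polynomials of degree at most $d$ at random points gives a code whose rate $R$ and relative distance $\delta$ satisfy $R+\delta=1-o(1)$. Explicit evaluation sets have stayed far from this tradeoff. Kopparty, Kumar and Sha asked for an explicit set that attains it and has an efficient decoder, and possibly local algorithms as well.

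We construct such sets for every fixed number of variables, over fields of polynomial size and any fixed characteristic. For every fixed $\eps>0$, the codes have $R+\delta\ge1-\eps$. A deterministic polynomial-time algorithm list decodes them from a $1-R-\eps$ fraction of errors, and the list has size at most $2/\eps$. One evaluation set serves all degrees at once.

The set is a union of constantly many blocks, each of which can be moved by a field automorphism that fixes all the others. The decoder uses these automorphisms to reduce to a problem of very low rate, which it solves with a new algorithm for finding linear forms that vanish on many given points.

We also show that in the plane the request for locality cannot be met. A bivariate code of constant rate and distance that approaches the Singleton bound is neither locally testable nor locally correctable with $o(n)$ queries, where $n$ is its length.
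\end{abstract}

\section{Introduction}

Codes made from low-degree polynomials are basic objects of coding theory, and they supply much of the algebraic structure used in proof systems and in pseudorandomness. To specify one, we choose a degree $d$ and a set $S\subseteq\F^m$ of $n$ points, and encode an $m$-variate polynomial of total degree at most $d$ by its values on $S$. The message space has dimension $k=\binom{m+d}{m}$, and the rate is $R=k/n$. The relative distance $\delta$ is determined by the largest number of points of $S$ on a single hypersurface of degree $d$. Any $k-1$ points lie on such a hypersurface, which gives the Singleton bound $R+\delta\le1+1/n$.

When $m=1$, every set $S$ attains this bound. When $m=2$, the known explicit sets over fields of polynomial size give the following asymptotic tradeoffs (see \cite{KKS}).
\begin{itemize}
\item Grids, which give Reed--Muller codes, have $R=(1-\delta)^2/2$.
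\item The CAP and GAP codes of Kopparty, Kumar and Sha \cite{KKS} have $\sqrt R+\sqrt\delta=1$. Their ``step'' set has $\delta=2/3-\sqrt{2R/3}$.
\item Points on an irreducible curve of degree $d+1$ have $\delta\ge1-2R$.
\end{itemize}
At rate $1/2$, none of these guarantees $\delta\ge0.09$, whereas random points give $\delta=1/2-o(1)$. The second open problem of \cite{KKS} asks for an explicit set that is as good as a random one and can be decoded efficiently, and it singles out the case $m=2$. It also raises the possibility of local decoding and local testing.

The plane presents a particular obstacle. A natural way to get both distance and a decoder is to put $S$ on a curve and regard the code as a subcode of a Reed--Solomon or algebraic geometry code. But a plane curve on which no polynomial of degree $d$ vanishes has degree more than $d$. B\'ezout's theorem then allows about $d^2\approx2k$ zeros, so this argument gives nothing at rate $1/2$ or above.

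\subsection{Our results}

Throughout, $m$ and $\eps$ are constants.\\

\noindent{\bf Theorem A (Informal):} {\em There are explicit sets of $n$ points in $\F^m$, with $|\F|=n^{O(1)}$ and any fixed characteristic, on which the polynomials of degree at most $d$ form a code with $R+\delta\ge1-\eps$, simultaneously for all $d$ with $R\le1-\eps$. These codes also come within $\eps$ of the generalized Singleton bound for list decoding (see Theorem~\ref{thm:main}).}\\

\noindent{\bf Theorem B (Informal):} {\em These codes can be list decoded from a $1-R-\eps$ fraction of errors in deterministic polynomial time, with at most $2/\eps$ codewords in the output (see Theorem~\ref{thm:main}).}\\

The radius $1-R$ is the list-decoding capacity. When $R\le1-3\eps$ and $n$ is large, Theorem B includes unique decoding up to half the minimum distance. Both theorems hold for arbitrary downward closed sets of monomials of individual degree at most $mn^{1/m}$, so they also cover bounds on individual or weighted degree.\\

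\noindent{\bf Theorem C (Informal):} {\em No bivariate polynomial evaluation code with $R,\delta=\Omega(1)$ and $R+\delta\ge1-o(1)$ is locally testable or locally correctable with $o(n)$ queries (see Theorem~\ref{thm:local} and Corollary~\ref{cor:local}).}\\

The cost of our construction is its field size. The exponents in the field size and in the running time are very large functions of $m$ and $1/\eps$, while random sets need only $|\F|=\omega(d)$.

\subsubsection{The evaluation set}

Our set is a union of $N=O(1)$ small blocks. The $w$th block is defined over $\F_{q^{\ell_w}}$, where $\ell_1,\dots,\ell_N$ are distinct large primes. We can therefore replace any one block by a Galois conjugate while leaving the others in place.

Suppose that a nonzero $f$ of degree $d$ vanishes on $T\subseteq S$. We go through the blocks in order. The current polynomial cannot vanish on much of \emph{every} conjugate of the next block, because these conjugates contain far more than $k$ points in total. We choose a conjugate on which it is mostly nonzero, and then conjugate the polynomial too.

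This yields $f_1,\dots,f_N$, where $f_w$ vanishes on the moved points of $T$ in earlier blocks and is mostly nonzero on the moved $w$th block. Blocks are small, so multiplying $f_w$ by polynomials of degree $\eps d$ separates the points within a block. We obtain a triangular family of nearly $|T|$ polynomials of degree $(1+\eps)d$. They are linearly independent, so $|T|$ is at most about $k$.

\paragraph{Decoding:} The automorphism that moves one block fixes the other evaluation points. By interpolation, it gives a linear relation among the conjugates of any nearby polynomial. Together, these relations confine the nearby polynomials to a space whose dimension over $\F_q(X)$ is bounded \emph{independently of the primes $\ell_w$}.

The remaining unknowns are a few polynomials over $\F_q$. Each received symbol gives one linear equation on their values, and that equation has many conjugates. So we face a decoding problem of very low rate, in which each position reveals only one linear combination of several unknown polynomials. Lemma~\ref{lem:forms} handles this problem using only linear algebra.

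\subsubsection{Comparison to CAP and GAP codes}

CAP and GAP codes need only fields of size $O(d)$, and GAP codes are locally testable when $m\ge3$. Their evaluation sets contain many collinear points, which is what makes their decoders work. Theorem C shows that in the plane such structure has a price. Low-weight parity checks force curves of low degree with many points, and too many such curves produce a codeword of low weight.

\subsection{Other Related Work}

Generic and random Reed--Solomon codes approach the generalized Singleton bound of Shangguan and Tamo \cite{ST,BGM,AGGLZ}, and so do other polynomial codes at generic points \cite{BDG}. These results provide neither explicit points nor decoders. Guruswami, Jin and Xing \cite{GJX} gave explicit list-decodable puncturings of Reed--Muller codes at low rate.

The univariate case saw major progress in 2026. In large characteristic, every Reed--Solomon code of constant rate can be list decoded up to capacity \cite{BCPZZ,Jer}, though this fails in small characteristic \cite{AGGb}. The closest work to ours is by Alrabiah, Goyal and Guruswami \cite{AGGa}. They construct explicit Reed--Solomon codes over fields of size $n^{O(1)}$ that achieve capacity with optimal list size, and give deterministic decoders. \emph{We claim nothing new for $m=1$.} We know their work through its descriptions in \cite{CGG,AGGb}. It also chooses special points in an extension field, so the methods may overlap. Applied to a Reed--Solomon code that contains the bivariate code, all of these results stop at radius $1-2R$.

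Several of our ingredients have earlier sources.
\begin{itemize}
\item Tamo, Ye and Barg \cite{TYB} used evaluation points of distinct prime degrees to repair Reed--Solomon codes.
\item Interpolation with conjugates of the received word is due to Guruswami and Xing \cite{GX}, who then pass to a subcode. We decode the whole code.
\item Multiplying by polynomials of small degree to prove distance appears in \cite{KKS}.
\item The partition argument in Section~\ref{sec:list} follows Chen and Zhang \cite{CZ}.
\item Lemma~\ref{lem:forms} concerns a polynomial analogue of solving a linear equation modulo an unknown divisor. Lattice methods for such problems \cite{HM,CH} assume an algebraic independence heuristic. Our lemma needs no such assumption, but applies only at very low rate.
\item That small dependent sets lie on curves of low degree is classical \cite{EP,Cou}.
\end{itemize}

Two questions remain open.
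\begin{enumerate}
\item Can an explicit bivariate code approach the Singleton bound over a field of size $O(d)$, or even of size $d^{c}$ with $c$ independent of $\eps$?
\item Does Theorem C hold for every fixed $m$?
\end{enumerate}

\paragraph{Organization:} Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:constr} defines the codes and states the main theorem. Section~\ref{sec:dist} proves the bounds on distance and list size, and Section~\ref{sec:dec} gives the decoder. Section~\ref{sec:local} treats locality.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection*{Codes based on polynomial evaluation}

A \emph{shape} is a nonempty finite set $E\subseteq\mathbb Z_{\ge0}^m$ that is downward closed in the coordinatewise order. Its code on $S$ consists of the evaluations of the polynomials whose exponent vectors lie in $E$. We write $k=|E|$ and $R=k/n$. We write $\agr(f,r)$ for the number of evaluation points at which $f$ agrees with a word $r$.

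Call $E$ \emph{admissible} for length $n$ if $E\subseteq[0,mn^{1/m}]^m$. The shape of total degree $d$ is admissible whenever $k\le n$, because $d^m/m!<k$.

\subsection*{Field extensions}

Let $K/\F_q$ be a finite extension with Galois group $G$. The group acts on $K(X)$ through coefficients, written $f\mapsto f^\tau$, and its fixed field is $\F_q(X)$. Note that $f^\tau(\tau\alpha)=\tau(f(\alpha))$. The \emph{rank} of a subset of $K(X)$ is the dimension of its span over $\F_q(X)$.

\begin{fact}[Artin]\label{fact:artin}
If $g_1,\dots,g_s\in K(X)$ have rank $s$, then the vectors $(g_1^\tau,\dots,g_s^\tau)$, for $\tau\in G$, span $K(X)^s$.
\end{fact}

\begin{fact}[Cramer]\label{fact:cramer}
Let $g_1,\dots,g_s\in K[X]$ have rank $s$ and degrees at most $D$. There is a nonzero $\bar c\in\F_q[X]$ of degree at most $sD$ with the following property. Every $g\in K[X]$ of degree at most $D$ in their $\F_q(X)$-span satisfies $\bar c\,g=\sum_jc_jg_j$ for unique $c_j\in\F_q[X]$, each of degree at most $sD$.
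\end{fact}

To see this, expand the $g_j$ in a basis of $K/\F_q$ and take $\bar c$ to be a nonzero $s\times s$ minor.

\subsection*{B\'ezout's theorem}

We use the following standard statements over algebraically closed fields. See \cite{Hei,Ful} for the first three and \cite{EGH} for the last.

\begin{fact}\label{fact:bezout}\leavevmode
\begin{enumerate}
\item[(a)] The degrees of the irreducible components of a linear section of an irreducible variety of degree $\Delta$ sum to at most $\Delta$.
\item[(b)] Each component of the zero set of a family of polynomials of degree at most $D$ in $r$ variables has degree at most $D^r$.
\item[(c)] A polynomial of degree $D$ that is not identically zero on an irreducible curve $\Gamma$ vanishes to order at most $D\deg\Gamma$ at any point of the normalization of $\Gamma$.
\item[(d)] Plane curves of degrees $g$ and $j$ with no common component have at most $gj$ common points. Every function on these points is the restriction of a polynomial of degree at most $g+j-2$.
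\end{enumerate}
\end{fact}

\section{Explicit Codes at Capacity}\label{sec:constr}

\begin{theorem}\label{thm:main}
Let $m\ge1$, $\eps\in(0,1)$ and $\kappa=(m+2)^m$. There are constants $N$ and $\Lambda$, depending only on $m$ and $\eps$, with the following property. For every $n\ge N$ and every prime power $q>\kappa n$, one can construct $n$ points in $K^m$, where $K=\F_{q^\Lambda}$, deterministically in time $q^{O_{m,\eps}(1)}$. For every admissible shape $E$ with $k\le(1-\eps)n$, the code of $E$ on these points satisfies the following.
\begin{enumerate}
\item[(i)] It has dimension $k$ and relative distance at least $1-R-\eps/5$.
\item[(ii)] For $1\le L\le2/\eps$, the average relative distance from any $L+1$ distinct codewords to any word is at least $\frac{L}{L+1}(1-R-\eps/2)$.
\item[(iii)] At most $2/\eps$ codewords lie within relative distance $1-R-\eps$ of any word. A deterministic algorithm finds them all using $n^{O_{m,\eps}(1)}$ operations in $\F_q$.
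\end{enumerate}
\end{theorem}

For a fixed characteristic we can take $q=O(n)$, so that $|K|=n^{O(1)}$.

\paragraph{Parameters.} Set
\[
\beta=\frac{\eps}{20m\kappa},\qquad L_0=\lfloor2/\eps\rfloor,\qquad
N=\left\lceil\max\{\beta^{-m},\,20L_0/\eps\}\right\rceil .
\]
Choose an integer $\ell$ such that
\begin{equation}\label{eq:ell}
\ell\ge\frac{10\kappa}{\eps}\max\left\{NL_0,\ \ 2^{L_0+1}L_0^2,\ \ \max_{1\le s\le N^N}s\,C(s,\eps/2)\right\}.
\end{equation}
Here $C(s,\rho)$ is the constant in Lemma~\ref{lem:forms}, which depends only on $s$ and $\rho$. Let $\ell_1,\dots,\ell_N$ be the first $N$ primes that are at least $\ell$, and let $\Lambda$ be their product.

Put $K_w=\F_{q^{\ell_w}}\subseteq K$. The group $G=\mathrm{Gal}(K/\F_q)$ is a product of cyclic groups $\langle\sigma_w\rangle$ of orders $\ell_w$. The automorphism $\sigma_w$ restricts to a generator of $\mathrm{Gal}(K_w/\F_q)$, and it fixes $K_{w'}$ pointwise for $w'\ne w$.

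\begin{definition}[The evaluation set]
Let $\gamma$ generate $\F_q^*$ and let $\theta_w$ generate $K_w^*$. Write $n=t_1+\dots+t_N$ with each $t_w\le t:=\lceil n/N\rceil$. Define
\[
B_w=\{\theta_w\gamma^i:0\le i<t_w\},\qquad S=B_1\cup\dots\cup B_N .
\]
With $b=\lfloor(m+1)n^{1/m}\rfloor+1$, the evaluation points are $(\alpha,\alpha^b,\dots,\alpha^{b^{m-1}})$ for $\alpha\in S$.
\end{definition}

The field and the generators can be found by exhaustive search in time $q^{O(1)}$. From now on we use $\alpha\in S$ to index the coordinates.

For $E'\subseteq\{0,\dots,b-1\}^m$, let $P(E')\subseteq K[X]$ be the span of the monomials $X^{x_1+x_2b+\dots+x_mb^{m-1}}$ with $x\in E'$. This space has dimension $|E'|$ and is stable under $G$. Its elements have degree less than $b^m\le\kappa n$. Our code is the evaluation of $P(E)$ on $S$.

Let $e=\lfloor\beta n^{1/m}\rfloor$, and define
\[
E_0=\{0,\dots,e\}^m,\qquad E_1=E+E_0,\qquad E_2=E_1+E_0 .
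\]
All three lie in $\{0,\dots,b-1\}^m$. We have $P(E_0)P(E)\subseteq P(E_1)$ and $P(E_0)P(E_1)\subseteq P(E_2)$.

Extending a shape by $2e$ in one direction adds $2e$ points to each of at most $b^{m-1}$ lines, and the result is again a shape. Together with our choice of parameters, this gives
\begin{equation}\label{eq:sizes}
|E_2|\le k+2emb^{m-1}\le k+\frac{\eps n}{10},\qquad
|E_0|\ge\beta^mn\ge\frac nN,\qquad t\le\frac{\eps n}{10L_0}.
\end{equation}
In particular $|E_0|\ge t$.

\begin{observation}\label{obs:blocks}
The sets $\sigma_w^jB_w$, for $1\le w\le N$ and $0\le j<\ell_w$, are pairwise disjoint. Every function from one of these sets to $K$ is the restriction of a polynomial in $P(E_0)$.
\end{observation}

\begin{proof}
The conjugates of $B_w$ lie in $K_w\setminus\F_q$, and these sets are disjoint for different $w$. If two conjugates of $B_w$ met, then $\theta_w^{q^j-1}$ would lie in $\F_q$ for some $0<j<\ell_w$. This is impossible, since $0<(q^j-1)(q-1)<q^{\ell_w}-1$.

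Each conjugate has the form $\{\theta\gamma^i:i<t_w\}$. Consider the matrix $((\theta\gamma^i)^x)_{i,x}$, where $X^x$ ranges over the monomials of $P(E_0)$. Up to scaling its columns, it is a Vandermonde matrix with nodes $\gamma^x$. These nodes are distinct because $x<\kappa n\le q-1$, and there are at least $t_w$ of them. So the matrix has rank $t_w$.
\end{proof}

\section{Distance and List Size}\label{sec:dist}

\subsection{Counting zeros}

The next lemma is the argument from the introduction, stated for matrices. Distance needs only the case $a=1$. The bound on list size uses larger $a$.

\begin{lemma}\label{lem:zeros}
Let $1\le a\le L_0$, and let $M$ be an $a\times a$ matrix with entries in $P(E_1)$ and $\det M\ne0$. For each $w$ and each $\alpha\in B_w$, let $Z_\alpha\subseteq K^a$ be a subspace that is spanned by vectors in $K_w^a$ and satisfies $M(\alpha)Z_\alpha=0$. Then
\[
\sum_{\alpha\in S}\dim Z_\alpha\le a(k+\eps n/5).
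\]
\end{lemma}

\begin{proof}
We choose $\tau_w\in\langle\sigma_w\rangle$ for $w=1,\dots,N$ in turn. Given the earlier choices, put $M_w=M^{\tau_1\cdots\tau_{w-1}}$. The nonzero polynomial $\det M_w$ has at most $a\kappa n$ roots. The $\ell_w$ conjugates of $B_w$ are disjoint, so we can choose $\tau_w$ such that $\tau_wB_w$ contains at most $a\kappa n/\ell$ of these roots.

Call $\alpha\in B_w$ \emph{kept} if $\det M_w(\tau_w\alpha)\ne0$. By \eqref{eq:ell}, at most $Na\kappa n/\ell\le\eps n/10$ points are not kept.

For $\alpha\in B_w$, write $\alpha^*=\tau_w\alpha$ and $Z_\alpha^*=\tau_wZ_\alpha$. Suppose that $\alpha\in B_{w'}$ with $w'<w$. The automorphism $\tau_1\cdots\tau_{w-1}$ acts on $K_{w'}$ as $\tau_{w'}$ does. Applying it to $M(\alpha)Z_\alpha=0$ gives
\begin{equation}\label{eq:earlier}
M_w(\alpha^*)Z_\alpha^*=0 .
\end{equation}

Consider the $K$-linear map
\[
\Psi:P(E_2)^a\longrightarrow\bigoplus_{\alpha\text{ kept}}\mathrm{Hom}_K(Z_\alpha^*,K),
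\]
whose $\alpha$-component sends a row vector $h$ to the functional $z\mapsto h(\alpha^*)z$. We show that $\Psi$ is onto.

Fix a kept $\alpha\in B_w$. By Observation~\ref{obs:blocks}, some $\lambda\in P(E_0)$ equals $1$ at $\alpha^*$ and $0$ on the rest of $\tau_wB_w$. For a row vector $y\in K^a$, let $h=\lambda\,yM_w\in P(E_2)^a$. By \eqref{eq:earlier}, $\Psi(h)$ vanishes at all points of earlier blocks. By the choice of $\lambda$, it vanishes at the other points of $B_w$. As $y$ varies, its $\alpha$-component takes every value, because $M_w(\alpha^*)$ is invertible. This triangular structure shows that $\Psi$ is onto.

The kept points therefore contribute at most $a|E_2|\le a(k+\eps n/10)$ to the sum. The other points contribute at most $a\eps n/10$.
\end{proof}

\begin{corollary}\label{cor:dist}
A nonzero polynomial in $P(E_1)$ has at most $k+\eps n/5$ zeros in $S$.
\end{corollary}

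\begin{proof}
Take $a=1$, with $Z_\alpha=K$ at the zeros and $Z_\alpha=0$ elsewhere.
\end{proof}

Since $P(E)\subseteq P(E_1)$ and $k+\eps n/5<n$, this proves Theorem~\ref{thm:main}(i).

\subsection{The list size}\label{sec:list}

\begin{theorem}\label{thm:list}
If $1\le L\le L_0$ and $f_0,\dots,f_L\in P(E)$ are distinct, then every $r\in K^S$ satisfies
\[
\sum_{j=0}^L\agr(f_j,r)\le n+L(k+\eps n/2).
\]
\end{theorem}

\begin{proof}
Let $I_\alpha=\{j:f_j(\alpha)=r_\alpha\}$ and $k'=k+\eps n/2$. For a set $I$ of indices, define
\[
\wt(I)=\sum_{\alpha\in S}\max\{|I_\alpha\cap I|-1,0\}.
\]
It suffices to show that $\wt(I)\le(|I|-1)k'$ for every nonempty $I$. We use induction on $|I|$, and the case $|I|=1$ is trivial. After relabelling and discarding the other indices, we may assume that $I=\{0,\dots,L\}$.

\paragraph{A partition of the list.} Let $a\ge1$ be the dimension of the affine span of the $f_j$ over $\F_q(X)$. Order them so that $f_0,\dots,f_a$ are affinely independent. Let $I^i$ consist of those $j$ for which $f_j$ lies in the affine span of $f_0,\dots,f_i$ but not in that of $f_0,\dots,f_{i-1}$. The sets $I^0,\dots,I^a$ partition $I$, and representatives of distinct parts are affinely independent.

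For nonempty $I'\subseteq I$, let $\mu(I')+1$ be the number of parts that $I'$ meets. Set $\mu(\emptyset)=0$. By the induction hypothesis,
\[
\wt(I)=\sum_{i=0}^a\wt(I^i)+\sum_\alpha\mu(I_\alpha)\le(L-a)k'+\sum_\alpha\mu(I_\alpha).
\]
It remains to show that $\sum_\alpha\mu(I_\alpha)\le ak'$.

\paragraph{A matrix of conjugates.} Let $g=(f_1-f_0,\dots,f_a-f_0)$. For a set $J$ of blocks, let $G_J$ be the group generated by the $\sigma_w$ with $w\in J$. Let $V_J$ be the $K(X)$-span of $\{g^\tau:\tau\in G_J\}$.

If $V_J\ne K(X)^a$, then $V_J$ is not stable under $G$, by Fact~\ref{fact:artin}. So adding some block to $J$ enlarges $V_J$. Starting from $J=\emptyset$, we reach $V_J=K(X)^a$ with $|J|<a$. Let $M$ be a nonsingular $a\times a$ matrix whose rows have the form $g^\tau$ with $\tau\in G_J$.

\paragraph{The subspaces $Z_\alpha$.} By Fact~\ref{fact:cramer}, we can write $\bar c\,(f_j-f_0)=g\cdot c^j$, where $c^j\in\F_q[X]^a$ has degree at most $a\kappa n$. For each $I'\subseteq I$, the matrix with rows $c^j-c^{j'}$, for $j,j'\in I'$, has rank at least $\mu(I')$. When $\mu(I')>0$, fix a nonzero minor of that size.

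Each such minor lies in $\F_q[X]$ and has degree at most $a^2\kappa n$. Its roots are closed under conjugation, so by Observation~\ref{obs:blocks} at most $a^2\kappa n/\ell$ of them lie in $S$.

Call $\alpha$ \emph{regular} if it is not a root of any of these minors and does not lie in a block of $J$. By \eqref{eq:ell} and \eqref{eq:sizes}, the number of irregular points is at most
\[
2^{L+1}a^2\kappa n/\ell+at\le\eps n/5 .
\]
For irregular $\alpha$, put $Z_\alpha=0$. For regular $\alpha\in B_w$, let $Z_\alpha$ be the span of the vectors $c^j(\alpha)-c^{j'}(\alpha)\in K_w^a$ with $j,j'\in I_\alpha$. Then $\dim Z_\alpha\ge\mu(I_\alpha)$.

Each spanning vector $z$ satisfies $g(\alpha)\cdot z=\bar c(\alpha)(f_j(\alpha)-f_{j'}(\alpha))=0$. The group $G_J$ fixes both $\alpha$ and $z$, so $M(\alpha)z=0$. Since $\mu(I_\alpha)\le a$ at every point, Lemma~\ref{lem:zeros} gives
\[
\sum_\alpha\mu(I_\alpha)\le a(k+\eps n/5)+a\eps n/5\le ak'. \qedhere
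\]
\end{proof}

Rearranging gives Theorem~\ref{thm:main}(ii). If $L_0+1$ codewords each had agreement at least $k+\eps n$ with a word, we would get $R+\eps+L_0\eps/2\le1$. This is false, because $L_0>2/\eps-1$. That proves the list size bound in part (iii).

\section{List Decoding}\label{sec:dec}

Fix a received word $r\in K^S$. Call $f\in P(E)$ \emph{close} if $\agr(f,r)\ge k+\eps n$. The decoder uses the following lemma, which we prove in Section~\ref{sec:forms}.

\begin{lemma}[Finding linear forms with many zeros]\label{lem:forms}
For every $s\ge1$ and $\rho\in(0,1]$, there is a constant $C(s,\rho)$ with the following property. Let $\F$ be a field and let $h\ge1$ be an integer. Let $A\subseteq\F^{1+s}$ be a set of $n_A\ge C(s,\rho)h$ points with distinct first coordinates. Call
\[
\Phi=\phi_0(X)+\phi_1(X)Y_1+\dots+\phi_s(X)Y_s,\qquad\phi_i\in\F[X],\quad\deg\phi_i\le h,
\]
\emph{rich} if it vanishes at $\rho n_A$ or more points of $A$.

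A deterministic algorithm using $n_A^{O_{s,\rho}(1)}$ field operations outputs a list of nonzero vectors $z\in\F[X]^{s+1}$ such that every rich $\Phi$ satisfies $\sum_iz_i\phi_i=0$ for some $z$ in the list.
\end{lemma}

\subsection{Reducing to a space of bounded rank}

\begin{lemma}\label{lem:rank}
In polynomial time we can compute an $\F_q$-subspace $U\subseteq P(E)$ that has rank at most $N^N$ and contains every close polynomial.
\end{lemma}

\begin{proof}
For each $w$, find $Q_{w,0},\dots,Q_{w,N}\in P(E_0)$, not all zero, such that
\[
\sum_{i=0}^NQ_{w,i}(\alpha)\,\sigma_w^i(r_\alpha)=0\qquad\text{for all }\alpha\in S\setminus B_w .
\]
This homogeneous linear system has $(N+1)|E_0|>n$ unknowns, so it has a nonzero solution. Let $U$ be the set of $f\in P(E)$ that satisfy
\begin{equation}\label{eq:rec}
\sum_{i=0}^NQ_{w,i}\,f^{\sigma_w^i}=0\qquad\text{for }w=1,\dots,N.
\end{equation}
These conditions are $\F_q$-linear, so we can compute $U$.

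Let $f$ be close. If $\alpha\notin B_w$ and $f(\alpha)=r_\alpha$, then $\sigma_w$ fixes $\alpha$, and so $f^{\sigma_w^i}(\alpha)=\sigma_w^i(r_\alpha)$. The left side of \eqref{eq:rec} is thus an element of $P(E_1)$ with at least $k+\eps n-t>k+\eps n/5$ zeros in $S$. By Corollary~\ref{cor:dist}, it is zero. Hence $f\in U$.

To bound the rank, let $i_w$ be the largest $i$ with $Q_{w,i}\ne0$. If some $i_w$ is $0$, then $U=0$. Otherwise, write $\sigma^x=\prod_w\sigma_w^{x_w}$ for $x\in\mathbb Z_{\ge0}^N$.

Suppose that $x_w\ge i_w$. Applying $\sigma^x\sigma_w^{-i_w}$ to the $w$th equation expresses $f^{\sigma^x}$ in terms of conjugates $f^{\sigma^{x'}}$ with $\sum x'<\sum x$. The coefficients lie in $K(X)$ and do not depend on $f\in U$. By induction, each conjugate of $f$ is a fixed $K(X)$-linear combination of those with $x_w<i_w$ for all $w$. There are at most $N^N$ of the latter. Fact~\ref{fact:artin} now shows that $U$ has rank at most $N^N$.
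\end{proof}

\subsection{Decoding inside a space of bounded rank}

For an affine $\F_q$-subspace $U=f_0+W$ of $P(E)$, define its \emph{affine rank} to be the rank of $W$.

\begin{lemma}\label{lem:step}
Let $U\subseteq P(E)$ be an affine $\F_q$-subspace of affine rank $s$, where $1\le s\le N^N$. In polynomial time we can compute affine subspaces of $U$, each of affine rank less than $s$, whose union contains all close polynomials in $U$.
\end{lemma}

\begin{proof}
Write $U=f_0+W$, and choose $g_1,\dots,g_s\in W$ of rank $s$. By Fact~\ref{fact:cramer}, each $f\in U$ satisfies
\[
\bar c\,(f-f_0)=\sum_jc_jg_j ,
\]
where $\bar c,c_j\in\F_q[X]$ have degree at most $h=s\kappa n$. The polynomial $\bar c\ne0$ is fixed, and the $c_j$ are $\F_q$-affine functions of $f$. Define
\[
\Phi_f=c_1+\bar c\,Y_1+c_2Y_2+\dots+c_sY_s\in\F_q[X,Y_1,\dots,Y_s].
\]
For each $\alpha\in S$ with $g_1(\alpha)\ne0$, form the point
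\[
p_\alpha=\left(\alpha,\ \frac{f_0(\alpha)-r_\alpha}{g_1(\alpha)},\ \frac{g_2(\alpha)}{g_1(\alpha)},\dots,\frac{g_s(\alpha)}{g_1(\alpha)}\right)\in K^{1+s}.
\]
If $f(\alpha)=r_\alpha$, then $\Phi_f(p_\alpha)=0$. Since $\Phi_f$ has coefficients in $\F_q$, it then vanishes at every conjugate of $p_\alpha$ as well.

Let $A$ consist of the points $\sigma_w^ip_\alpha$, for all $w$, all $\alpha\in B_w$ with $g_1(\alpha)\ne0$, and $0\le i<\ell$. Their first coordinates are distinct by Observation~\ref{obs:blocks}. By Corollary~\ref{cor:dist} and the bound $k\le(1-\eps)n$, we have $\ell\eps n/2\le|A|\le\ell n$. So \eqref{eq:ell} gives $|A|\ge C(s,\eps/2)h$.

By the same corollary, a close $f\in U$ agrees with $r$ at $\eps n/2$ or more points where $g_1\ne0$. Hence $\Phi_f$ is rich for $\rho=\eps/2$.

Apply Lemma~\ref{lem:forms} over $K$. For each output vector $z$, let $U_z$ be the set of $f\in U$ for which the coefficient vector of $\Phi_f$ is orthogonal to $z$. This is an $\F_q$-affine condition on $f$. We output the nonempty sets $U_z$, which together contain all close polynomials in $U$.

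Suppose that some $U_z$ had affine rank $s$. It would contain $s+1$ polynomials that are affinely independent over $\F_q(X)$. Their coefficient vectors share the nonzero entry $\bar c$, so these vectors would be linearly independent over $\F_q(X)$, and hence over $K(X)$. They could not all be orthogonal to $z\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Compute $U$ by Lemma~\ref{lem:rank}, and apply Lemma~\ref{lem:step} recursively. A space of affine rank $0$ is a single polynomial, which we output if it is close. The recursion has depth at most $N^N$ and polynomial branching, so it takes polynomial time. Every close polynomial appears at some leaf.
\end{proof}

\subsection{Finding linear forms with many zeros}\label{sec:forms}

We now prove Lemma~\ref{lem:forms}. The plan is to interpolate varieties through suitable subsets of $A$. We show that a rich form vanishes on a component of one of these varieties, and we detect that component by a local computation at one of its points.

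For $A'\subseteq A$, let $H_{A'}(D,v)$ be the dimension of the space of functions on $A'$ given by polynomials of degree less than $D$ in $X$ and total degree at most $v$ in $Y_1,\dots,Y_s$.

\begin{claim}\label{clm:growth}
$H_{A'}(D+h,v+1)\le\left(1+\frac hD\right)\left(1+\frac s{v+1}\right)H_{A'}(D,v)$.
\end{claim}

\begin{proof}
Regard $A'$ as a subset of $\mathbb P^1\times\mathbb P^s$. Fix a monomial order, and call a monomial \emph{standard} if it is not in the initial ideal of the bihomogeneous ideal of $A'$. Then $H_{A'}(D,v)$ is the number of standard monomials among the $D\binom{v+s}s$ monomials of bidegree $(D-1,v)$. Divisors of standard monomials are standard.

Take a uniformly random monomial of degree $j+1$ in $r$ variables, and divide it by a variable chosen with probability proportional to its exponent. The result is uniform among monomials of degree $j$. Indeed, the probability of obtaining the exponent vector $x$ is proportional to $\sum_i(x_i+1)=j+r$.

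It follows that the fraction of monomials that are standard cannot increase when either degree increases. Comparing the total numbers of monomials gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
Set
\[
v=\lceil16s/\rho\rceil,\qquad D=\lceil16h/\rho\rceil,\qquad
u=\lceil8(s+1)(v+1)^s/\rho\rceil,\qquad C(s,\rho)=68u(v+1)^s/\rho^2 .
\]
Write $\rk(A')=H_{A'}(D,v)$. This is the rank function of a linear matroid on $A$. Since $D\le17h/\rho$, we have $n_A\ge D$ and
\begin{equation}\label{eq:small}
u\cdot\rk(A)\le uD(v+1)^s\le\rho n_A/4 .
\end{equation}

\paragraph{The algorithm.} Put $A_1=A$. While $A_j$ is nonempty, choose a basis $W_j$ of $A_j$ in the matroid, and put $A_{j+1}=A_j\setminus W_j$.

Let $\mathcal I_j$ be the ideal generated by the polynomials that vanish on $A_j$, have degree less than $D+h$ in $X$, and have degree at most $v+1$ in the $Y_i$. Set
\[
\Delta=(D+h+v)^{s+1},\qquad\omega=(s+1)h\Delta+1 .
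\]
For each $j$ and each $p\in A_j$, with maximal ideal $\mathfrak m_p$, compute the $\F$-vector space
\[
\mathcal L_{j,p}=\Big\{\Phi=\phi_0+\sum_i\phi_iY_i\ :\ \deg\phi_i\le h\text{ for all }i,\ \ \Phi\in\mathcal I_j+\mathfrak m_p^\omega\Big\}.
\]
If the coefficient vectors of its elements do not span $\F(X)^{s+1}$, output a nonzero $z\in\F[X]^{s+1}$ orthogonal to all of them.

The quotient by $\mathfrak m_p^\omega$ has dimension at most $\omega^{s+1}$. So every step is linear algebra of polynomial size.

\paragraph{Separating the zeros of a rich form.} Fix a rich $\Phi$, and let $T$ be its set of zeros in $A$. Multiplication by $\Phi$ produces functions that vanish on $T$, and it is injective on functions on $A_j\setminus T$. With Claim~\ref{clm:growth}, this gives
\[
\rk(A_j\cap T)+\rk(A_j\setminus T)\le H_{A_j}(D+h,v+1)\le(1+\rho/4)\rk(A_j).
\]
Write $r_j=|W_j|=\rk(A_j)$, with $r_j=0$ after the last round. The sequence $r_j$ is nonincreasing, and
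\[
\rk(A_j\setminus T)\le(1+\rho/4)r_j-|W_j\cap T| .
\]
We sum over all rounds. Since $\sum_jr_j=n_A$ and $\sum_j(r_j-r_{j+u})\le ur_1$, inequality \eqref{eq:small} gives
\[
\sum_j\big(r_{j+u}-\rk(A_j\setminus T)\big)\ge|T|-\frac{\rho n_A}4-ur_1\ge\frac{\rho n_A}2 .
\]
Any $D$ points of $A$ are independent, because their first coordinates are distinct. So there are at most $n_A/D+1\le2n_A/D$ rounds, and some $j$ satisfies
\[
r_{j+u}-\rk(A_j\setminus T)\ge\rho D/4 .
\]

Fix this $j$. Call $p\in A_j$ \emph{separated} if it lies outside the matroid closure of $A_j\setminus T$. The sets $W_j,\dots,W_{j+u}$ are disjoint independent subsets of $A_j$, each of size at least $r_{j+u}$. Each therefore contains at least $\rho D/4$ separated points. So there are more than $2(s+1)D(v+1)^s$ separated points in all.

If $p$ is separated, some polynomial $Q$ of degree less than $D$ in $X$ and at most $v$ in the $Y_i$ vanishes on $A_j\setminus T$ but not at $p$. Then $Q\Phi\in\mathcal I_j$. Since $Q$ is a unit modulo $\mathfrak m_p^\omega$, we get $\Phi\in\mathcal L_{j,p}$. It remains to find a separated $p$ at which the algorithm produces an output.

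\paragraph{A curve through a separated point.} Let $V$ be the zero set of $\mathcal I_j$ over $\overline\F$. It is an open subset of a linear section of $\mathbb P^1\times\mathbb P^s$, embedded by the forms of bidegree $(D+h-1,v+1)$. This embedding has degree
\[
(s+1)(D+h-1)(v+1)^s\le2(s+1)D(v+1)^s .
\]
By Fact~\ref{fact:bezout}(a), $V$ has at most this many irreducible components. A component on which $X$ is constant contains at most one point of $A$. So some separated point $p$ lies on a component $Z$ on which $X$ is nonconstant. By Fact~\ref{fact:bezout}(b), $Z$ has degree at most $\Delta$ in $\overline\F^{1+s}$.

If $\dim Z\ge2$, cut $Z$ with a hyperplane through $p$ that contains no component of $Z\cap\{X=X(p)\}$, and keep a component through $p$. The dimension drops by one, the degree does not increase, and $X$ remains nonconstant. Repeating this, we obtain an irreducible curve $\Gamma\subseteq V$ through $p$, of degree at most $\Delta$, on which $X$ is nonconstant.

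\paragraph{The algorithm produces an output at $p$.} Otherwise $\mathcal L_{j,p}$ contains $s+1$ forms whose coefficient matrix has nonzero determinant $\psi(X)$, of degree at most $(s+1)h$. By Cramer's rule, $\psi$ is an $\F[X]$-linear combination of these forms. Hence $\psi\in\mathcal I_j+\mathfrak m_p^\omega$.

The ideal $\mathcal I_j$ vanishes on $\Gamma$. So $\psi$ vanishes to order at least $\omega$ at a point above $p$ on the normalization of $\Gamma$. But $\psi$ is not identically zero on $\Gamma$, and Fact~\ref{fact:bezout}(c) bounds this order by $(s+1)h\Delta<\omega$. This contradiction proves the lemma.
\end{proof}

\section{Locality in the Plane}\label{sec:local}

In this section, $S\subseteq\F^2$ is an arbitrary evaluation set over an arbitrary finite field, and the messages have total degree at most $d$. We consider a sequence of such codes with $d\to\infty$, with $R$ and $\delta$ bounded away from zero, and with $R+\delta\ge1-o(1)$. In particular $n=\Theta(d^2)$.

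\begin{theorem}\label{thm:local}
If $w=o(n)$, then the supports of the dual codewords of weight at most $w$ cover at most $k+o(n)$ coordinates.
\end{theorem}

\begin{proof}
Extending the field does not change the minimum distance of a linear code, so we work over $\overline\F$. Our hypothesis says that
\begin{equation}\label{eq:few}
\text{every curve of degree at most $d$ contains at most $(1/2+o(1))d^2$ points of $S$.}
\end{equation}

\paragraph{Short checks lie on curves with many points.} Let $e=\lfloor\sqrt{2w}\rfloor=o(d)$. Let $\lambda\ne0$ be a dual codeword with support $T$, where $|T|\le w$. Take a nonzero polynomial $F$ of least degree that vanishes on $T$. Its degree is at most $e$, since $\binom{e+2}2>w$.

Let $\Gamma$ be the curve defined by an irreducible factor $F_0$ of $F$, and let $g$ be its degree. By minimality, $F/F_0$ does not vanish on all of $T$. Multiplying $\lambda$ by the values of $F/F_0$ gives a nonzero vector that is supported on $\Gamma\cap S$ and is orthogonal to all polynomials of degree at most $d-e$.

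By Fact~\ref{fact:bezout}(d), every polynomial of degree at most $j=d-2e$ that vanishes on $\Gamma\cap S$ must then be a multiple of $F_0$. Therefore
\[
|\Gamma\cap S|\ge\binom{j+2}2-\binom{j-g+2}2\ge g(d-3e).
\]
So the supports are covered by a finite family $\mathcal C$ of distinct irreducible curves of degree $o(d)$, where each $\Gamma\in\mathcal C$ contains at least $(1-o(1))d\deg\Gamma$ points of $S$.

\paragraph{The total degree of $\mathcal C$ is at most $(1+o(1))d$.} Suppose instead that along a subsequence it is at least $(1+\eta)d$, for a constant $0<\eta\le1/4$. Choose a subfamily $\mathcal C_1$ of total degree between $(1-o(1))d$ and $d$. Choose a disjoint subfamily $\mathcal C_2$ of total degree $(\eta-o(1))d$.

For $x\in S$, let $\nu(x)$ be the number of curves of $\mathcal C_1$ through $x$, and let $U=\{x\in S:\nu(x)\ge1\}$. We have $\sum\nu\ge(1-o(1))d^2$, and B\'ezout's theorem gives $\sum\nu(\nu-1)\le d^2$. Hence
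\[
0\le\sum_{x\in U}(\nu(x)-2)^2=\sum\nu(\nu-1)-3\sum\nu+4|U|\le4|U|-(2-o(1))d^2 .
\]
Together with \eqref{eq:few}, this shows that $|U|=(1/2+o(1))d^2$ and that only $o(d^2)$ points have $\nu=1$.

By B\'ezout's theorem, a curve $\Gamma\in\mathcal C_2$ contains at most $d\deg\Gamma/2$ points with $\nu\ge2$. The curves of $\mathcal C_2$ have at most $\eta^2d^2/2$ pairwise intersections in total. So they cover at least $(\eta/2-\eta^2/2-o(1))d^2$ points of $S\setminus U$.

Now add $\mathcal C_2$ to $\mathcal C_1$, and delete curves of $\mathcal C_1$ of total degree $(\eta+o(1))d$ so that the total degree is again at most $d$. A point of $U$ that becomes uncovered either had $\nu=1$ or lies on two deleted curves. There are at most $(\eta^2/2+o(1))d^2$ such points. The new family therefore covers at least
\[
(1/2+\eta/2-\eta^2-o(1))d^2
\]
points of $S$. This contradicts \eqref{eq:few}.

\paragraph{Counting the covered points.} Assign each point of $S$ covered by $\mathcal C$ to one curve through it. Delete curves in increasing order of assigned points per unit of degree, until the total degree is at most $d$. We delete total degree $o(d)$, so we lose an $o(1)$ fraction of the covered points. By \eqref{eq:few}, $\mathcal C$ covers at most $k+o(n)$ points.
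\end{proof}

\begin{corollary}\label{cor:local}
For these codes, no algorithm making $o(n)$ possibly adaptive queries can do either of the following with success probability $2/3$ on every input.
\begin{enumerate}
\item Distinguish codewords from words at distance at least $\delta n/4$ from the code.
\item Given an index $i$ and a word within distance $1$ of a codeword $c$, output $c_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that the algorithm makes fewer than $w=o(n)$ queries. Let $I$ be the set of coordinates that are not covered in Theorem~\ref{thm:local}, so that $|I|\ge(\delta-o(1))n$. Let $c$ be a uniformly random codeword, and let $z$ be a fixed vector supported on $I$.

For any set $Q$ of at most $w$ coordinates, every dual codeword supported in $Q$ is orthogonal to $z$. So $z|_Q$ is the restriction of a codeword, and $c|_Q$ and $(c+z)|_Q$ have the same distribution. Thus no algorithm with $w$ queries can distinguish $c$ from $c+z$.

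Taking $z$ of weight $\lfloor\delta n/3\rfloor$ rules out the first task. For the second, take $z$ to be the unit vector at some $i\in I$. Comparing the algorithm's answer with the $i$th symbol of its input would distinguish $c$ from $c+z$ using at most $w$ queries.
\end{proof}

\end{document}
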